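# Online Multiway Matching Needs Only Polylogarithmically More Patience than a Prophet

Claude

*Autonomous unpublished manuscript*

**Abstract.** Items of i.i.d. types arrive over time, can wait for a limited time called the patience, and are matched in groups of at most $k$ for rewards in $[0,1]$. We prove that the reward rate of a prophet with patience $L$, who knows all future arrivals, can be earned up to an error $\eta$ by an online policy with patience $L\cdot\mathrm{poly}(k,\log(L/\eta))$. Batching needs patience of order $L/\eta$. Our bound holds for every distribution and every reward function, does not depend on the number of types, and requires no general position gap. We also give a convex program that determines the optimal trade-off between patience and reward, up to a factor of the same form in the patience. As an application, we find the optimal worst-case loss exponent for two-sided matching with $d$-dimensional features, smooth rewards and arbitrary distributions.

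*Key words:* Dynamic matching, prophet benchmark, General Position Gap, planted models, linear response

## 1. Introduction

**Problem Setup (informal):** Items arrive at unit rate, with types drawn independently from a known distribution $\lambda$. A decision maker may match any group of at most $k$ items, and collects a reward that depends on their types. An item that has waited longer than $L$ is lost. Examples include the following.

1. *Exchange markets.* Items are patient–donor pairs, and groups are short cycles. A type includes tissue information, so it may never appear twice.
2. *Ride pooling and feature-based matching.* Types are points of $\mathbb R^d$, and the reward measures how well they fit together.
3. *Assembly and packing.* Groups are orders with their components, or the contents of a bin.

We ask how much reward a given amount of waiting can buy, and how much of it requires knowing the future.

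Batching gives a first answer. If we cut time into intervals of length $L/\eta$ and match optimally within each, we lose at most $\eta$ per unit time against a prophet with patience $L$. Batching cannot do better in general. With two equally likely types that match only each other, the prophet loses about $1/L$ per unit time, and batches need length about $L^2$ to equal this.

**Static Planning Problem and General Position Gap:** Represent a group by its vector of type counts $S\in\mathbb N^n$, and let $M$ be the matrix with these columns. The static planning problem is
$$\mathsf{OPT}(\lambda)=\max\{r\cdot x:\ Mx=\lambda,\ x\ge0\}.\tag{SPP}$$
The general position gap (GPG) condition asks that one basis stay optimal when $\lambda$ moves by $\epsilon$. Under GPG, Gupta (2024) tracks this basis greedily with regret $O(n^3/\epsilon)$ at all times. This says little when types are numerous, since $\epsilon$ is at most of order $1/n$.

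We replace GPG by two convex constraints on $x$. The first says that the planned groups can be found among about $L$ items. The second says that $M$ has a well-behaved approximate inverse at each time scale. These constraints are not assumptions on the instance: we show that the matching rates of every prophet essentially satisfy them.

**Tape-reading algorithm:** A policy that commits an arrival to a fully specified group must wait for the exact missing types. Our policy instead leaves waiting items unexamined, on one "tape" per type. It reads the tapes at adaptive speeds, so that the items found have the law of a random batch with matches planted in it. The randomness of the arrivals then shows up only in the positions of the reading pointers. We steer these pointers using the prophet's linear response to a change in its input.

**Prior Work:** Bounded regret under GPG is due to Kerimov, Ashlagi and Gurvich (2024), Gupta (2024) and Wei, Xu and Yu (2023). Kerimov et al. (2025) obtain the optimal dependence on $\epsilon$ with static priorities for two-way matching. Mathieu (2026) studies stability without general position. These results concern a fixed finite set of types.

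Sharp trade-offs with many types are known in particular models. These include random compatibility graphs (Anderson et al. 2017, Akbarpour et al. 2020), spatial matching (Kanoria 2021), and feature-based matching with supply available in advance (Chen et al. 2023). For general rewards and equal patience, constant competitive ratios are known in related models (Ashlagi et al. 2023, Pavone et al. 2022, Arnosti et al. 2026). We know of no earlier improvement on batching for general instances.

Several of our tools are borrowed. The sampler of Section 2 is the Poisson version of Föllmer's process (Budhiraja et al. 2011, Klartag and Lehec 2019), realized by random time changes (Kurtz 1980). It is close in spirit to the soft local times of Popov and Teixeira (2015). Hiding a planted structure among random items comes from proofs of the spread lemma (Frankston et al. 2021, Mossel et al. 2022). Our stages follow the nibble and absorption methods of hypergraph packing. Lemma 2 adapts the entropy proof of the level-one inequality (Impagliazzo et al. 2014).

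**Summary of Contributions:**

- In every multiway matching instance, a factor $\mathrm{poly}(k,\log(L/\eta))$ in patience makes up for not knowing the future (Theorem 1).
- A convex program characterizes the achievable trade-off (Theorem 2).
- Online guarantees can therefore be proved by offline LP duality. For two-sided matching with smooth rewards in dimension $d$, this gives loss $\tilde O(L^{-\min\{1,2/d\}})$ for every distribution, and the exponent is optimal (Theorem 3).

**Notation:** For $X,U\in\mathbb N^n$ we write $|U|=\sum_iU_i$, $\lambda^U=\prod_i\lambda_i^{U_i}$, $U!=\prod_iU_i!$ and $[X]_U=\prod_iX_i(X_i-1)\cdots(X_i-U_i+1)$. Binomial coefficients of vectors are products over coordinates. $\mathrm{Poi}(\mu)$ has independent Poisson coordinates with means $\mu_i$, and $e_i$ is a unit vector. The norm $\|\cdot\|_p$ is the $L^p$ norm of a random variable. The letter $C$ denotes absolute constants, $\log$ has base 2, and $\tilde O$ hides powers of logarithms.

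**Outline:** Sections 2 and 3 develop the two basic tools. Section 4 states the results, Section 5 gives the algorithm, and Section 6 analyzes it. The remaining proofs are in the Appendix.

## 2. Prelude – Reading a prescribed batch from Poisson tapes

A *tape* is a unit-rate Poisson process on $\mathbb R_+$. Take $n$ independent tapes, each with a pointer that moves to the right and collects the points it passes. Let $\nu$ be a law on $\mathbb N^n$ with full support and finite mean, and define
$$c_i(X)=(X_i+1)\,\nu(X+e_i)/\nu(X).$$

**Lemma 1.** *The pointers can be moved, using only the points already passed, so that the vector $X$ of collected counts has law $\nu$. If $\Lambda_i$ is the distance moved on tape $i$, then:*

*(a) the unread parts are independent tapes, independent of everything read;*

*(b) during the reading, the counts minus the distances are martingales with unit jumps and no common jumps, so $\mathbb E\Lambda=\mathbb EX$;*

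*(c) $\|\Lambda_i\|_p\le\|c_i(X)\|_p$ for all $p\ge1$.*

*Proof.* Draw $X\sim\nu$ and give its items independent uniform marks in $[0,1]$. Let $Z(\theta)$ count the items with marks at most $\theta$. Given $Z(\theta)$, the earlier marks are independent of $X$. Hence $Z$ is a Markov birth process with rates
$$\rho_i(\theta,y)=\frac{\mathbb E[X_i-y_i\mid Z(\theta)=y]}{1-\theta}=\mathbb E[c_i(X)\mid Z(\theta)=y].$$
The second equality follows by shifting $d$ to $d+e_i$ in
$$\mathbb P(Z(\theta)=y,\ X=y+d)=\nu(y+d)\binom{y+d}{y}\theta^{|y|}(1-\theta)^{|d|}.$$

Now run an internal clock $\theta$ from 0 to 1. Move pointer $i$ at speed $\rho_i(\theta,y)$, where $y$ is the vector collected so far. The distances to the next points are independent exponentials. By memorylessness, the collected counts have the law of $Z$, and (a) and (b) hold. Finally, $\Lambda_i=\int_0^1\mathbb E[c_i(X)\mid Z(\theta)]\,d\theta$, so the inequalities of Minkowski and Jensen give (c). ∎

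Thus we may choose the law of the batch. If $c_i(X)$ is of order $\tau\lambda_i$, the reading uses about $\tau$ time units of arrivals of type $i$, however rare that type is.

## 3. Intermezzo – The linear response of an offline rule

For $t>0$, define a norm on $\mathbb R^n$ by
$$\|g\|_{(t)}=\min_{g=g'+g''}\Big\{\Big(t\sum_i\lambda_i(g_i')^2\Big)^{1/2}+t\sum_i\lambda_i|g_i''|\Big\}.$$
The next lemma limits how strongly any rule can make its use of a group depend on the arrival counts.

**Lemma 2.** *Let $A\sim\mathrm{Poi}(t\lambda)$ and $|S|\le k$. Let $F$ be a random variable with $0\le F\le[A]_S$ and $\mathbb EF\le b$, where $b>0$. Then the vector $g_i=\mathrm{Cov}(F,A_i)/(t\lambda_i)$ satisfies*
$$\|g\|_{(t)}\le b\Big(k+5+4\ln^+\frac{(t\lambda)^S}{b}\Big).$$

*Proof.* Put $\mu=t\lambda$ and assume $\mathbb EF>0$. Let $\nu$ be the law of $A-S$ under the measure with density $F/\mathbb EF$. Since $[a+S]_S\,\mathbb P(A=a+S)=\mu^S\,\mathbb P(A=a)$, the density of $\nu$ with respect to $\mathrm{Poi}(\mu)$ is at most $e^h$, where $h=\ln(\mu^S/\mathbb EF)$.

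Write the mean of $\nu$ as $(\mu_if_i)_i$, and let $\Phi(f)=f\ln f-f+1$. Then
$$h\ge \mathrm{KL}(\nu\,\|\,\mathrm{Poi}(\mu))=\mathrm{KL}(\nu\,\|\,\mathrm{Poi}(\mu f))+\sum_i\mu_i\Phi(f_i)\ge\sum_i\mu_i\Phi(f_i).$$
We have $\Phi(f)\ge(f-1)^2/3$ for $f\le2$ and $\Phi(f)\ge(f-1)/3$ for $f>2$. Splitting the coordinates accordingly gives $\|f-1\|_{(t)}\le\sqrt{3h}+3h\le1+4h$.

Since $g_i=\mathbb EF\,(S_i/\mu_i+f_i-1)$, it follows that $\|g\|_{(t)}\le\mathbb EF\,(k+1+4h)$. To finish, use $\mathbb EF\,\ln(b/\mathbb EF)\le b$. ∎

## 4. Main act – Model and Results

**Types and matching configurations:** There are $n$ types with probabilities $\lambda_i>0$. Fix $k\ge2$. Every $S\in\mathbb N^n$ with $1\le|S|\le k$ is a configuration, with reward $r_S\in[0,1]$. A forbidden group has reward 0, and matching it means discarding its items.

**Arrival and matching process:** Type $i$ arrives as a Poisson process of rate $\lambda_i$, independently across types. With patience $L$, a match made at time $t$ may use only items that arrived in $[t-L,t]$. Each item is used at most once.

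Let $V^{\rm on}(L)$ be the supremum of the long-run expected reward rates of online policies, which may randomize. Let $\mathsf{OFF}_L(t)$ be the largest total reward of disjoint groups of items from $[0,t]$, where the arrival times in each group differ by at most $L$. Its mean is superadditive in $t$, so the prophet's reward rate is
$$V^{\rm off}(L)=\lim_{t\to\infty}\mathbb E\,\mathsf{OFF}_L(t)/t=\sup_t\mathbb E\,\mathsf{OFF}_L(t)/t.$$
We have $V^{\rm on}(L)\le V^{\rm off}(L)\le\mathsf{OPT}(\lambda)$. The *regret* at time $t$ is $t\,\mathsf{OPT}(\lambda)$ minus the expected reward collected by then. It bounds the regret against the hindsight optimum with unlimited patience.

**Regular plans:** A *plan* is a feasible solution $x$ of (SPP). Every plan has $r\cdot x\le1$.

**Definition 1.** Let $L,K\ge1$ and $T\ge2$. A plan is *$L$-thick* if
$$\sum_Sx_S[S]_J\le L^{|J|-1}\lambda^J\qquad\text{for all nonzero }J\in\mathbb N^n.\tag{1}$$
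It is *$(L,K,T)$-regular* if, in addition, for each $t\in\{L,2L,4L,\dots\}$ with $t\le T$, there are matrices $Y$ and $R$, with rows $Y_S$ and $R_j$, such that
$$MY+R=I,\qquad\|Y_S\|_{(t)}\le Ktx_S,\qquad\|R_j\|_{(t)}\le KL\lambda_j.\tag{2}$$

An imbalance $\xi$ that builds up over time $t$ is thus split into a change of plan $Y\xi$ and a remainder $R\xi$ that may wait. GPG provides an exact version of this. The inverse of the basis has entries $O(x_S/\epsilon)$, so (2) holds with $R=0$ and constant $K$ once $t\ge\epsilon^{-2}$.

**Main Results:**

**Theorem 1.** *For every instance, every $L\ge1$ and every $\eta\in(0,1/2]$, there is an online policy with patience*
$$L'=Ck^{16}L\log^9(kL/\eta)$$
*whose expected reward by time $t$ is at least $(V^{\rm off}(L)-\eta)\,t-L'$ for all $t\ge0$. In particular,*
$$V^{\rm off}(L)-\eta\le V^{\rm on}(L')\le V^{\rm off}(L').$$

The constraints (1) and (2) are jointly convex in $x$ and the matrices. The next theorem places the value of (SPP) with these constraints between the prophet and the online optimum.

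**Theorem 2.** *Let $T\ge2$.*

*(a) For $L\ge k$, there is a $(2L,\,Ck\log T,\,T)$-regular plan with $r\cdot x\ge V^{\rm off}(L)-2/T$.*

*(b) For every $(L,K,T)$-regular plan $x$, there is an online policy with patience $L'=Ck^{13}K^2L\log^7T$ whose expected reward by time $t$ is at least $t\,r\cdot x-L'$ for all $t\le T$.*

Thickness alone already gives a regret bound, with no gap condition and no explicit dependence on $n$.

**Corollary 1.** *If (SPP) has an $L_0$-thick optimal solution and $T\ge\max\{L_0,2\}$, then some online policy has regret at most $Ck^{15}\sqrt{L_0T}\log^7T$ at all times $t\le T$.*

**Remark 1 (General type spaces).** Theorem 1 holds for measurable rewards on any probability space of types. Choose a finite partition such that averaging the reward over products of cells changes it by at most $\zeta$ in $L^1$, for each group size. Summing over all groups of span at most $L'$ shows that the expected reward rate of any schedule changes by at most $k(2L')^{k-1}\zeta$. Since $L'$ does not depend on the partition, we may apply the theorem with $\eta/2$ and take $\zeta$ small.

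**Remark 2 (Average waiting).** The prophet's deadline cannot be replaced by a bound on its average waiting time. Take $n$ equally likely types, and give reward 1 only to pairs of equal type. A prophet can pair such twins within intervals of length $\sqrt n$ and discard all other items on arrival. It earns $\Theta(n^{-1/2})$ per unit time while holding $O(1)$ items on average. An online policy holding $b$ items on average earns at most $b/n$.

For the application, let the type space be the disjoint union of compact metric spaces $\mathcal X$ and $\mathcal Y$. Only pairs with one item from each side earn a reward, and $r:\mathcal X\times\mathcal Y\to[0,1]$ is continuous. The *transform* of $u:\mathcal Y\to[0,\infty]$ is $u^*(x)=\sup_y(r(x,y)-u(y))^+$, and likewise with the sides exchanged. Let $\mathcal A$ be the class of functions whose restriction to each side is a transform.

**Theorem 3.** *Suppose that for some $q\ge1$ and all $\varepsilon\le1$, the class $\mathcal A$ has a sup-norm $\varepsilon$-net of size at most $\exp(H_0\varepsilon^{-q})$. Then, for every $\lambda$,*
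$$\mathsf{OPT}(\lambda)-V^{\rm on}(L)=\tilde O(L^{-1/q}).$$
*For each $T$, some online policy has regret $\tilde O(T^{q/(q+1)})$ at all times $t\le T$. The constants depend only on $H_0$ and $q$. If both sides are $[0,1]^d$, one can take $q=d$ for Lipschitz rewards and $q=\max\{1,d/2\}$ for twice continuously differentiable rewards.*

Both exponents of $L$ are optimal in the worst case. Let the two sides be uniform and arrive at equal rates. The nearest of an item's $O(L)$ candidates is typically at distance $\Omega(L^{-1/d})$. This gives loss $\Omega(L^{-1/d})$ for $r=1-\|x-y\|/\sqrt d$, and $\Omega(L^{-2/d})$ for $r=1-\|x-y\|^2/d$. For $r\equiv1$ the loss is $\Omega(1/L)$, because the expected imbalance over time $CL^2$ exceeds by $\Omega(L)$ the number of items that can be matched across the ends.

## 5. Tape-Reading Algorithm

Fix an $(L,K,T)$-regular plan $x$. Items pass through $m$ stages, which work in rounds. In each round a stage reads a batch consisting of planted matches and independent *decoys*. It proposes the matches and hands the decoys to the next stage. Decoys of the last stage return to the first as *anchors*, for which partners are planted.

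**Parameters:** Set
$$p=\lceil2\log T\rceil,\qquad\tau=5k^3pL,\qquad s_a=\tau(1+1/k)^{-a},\qquad\gamma_a=s_{a-1}-s_a=s_a/k.$$
Let $m$ be the least index with $s_m\le\gamma_1/(2k)$. Then $2\le m\le Ck^2$ and
$$s_a\ge\tau/(5k^2)=pkL\qquad(0\le a\le m).\tag{3}$$
With the absolute constant $C_1$ of Lemma 5, set
$$\delta=\frac1{80k^3p},\qquad N_0=\big\lceil(C_1kp^2K/\delta)^2\big\rceil,\qquad N_\ell=2^\ell N_0,\qquad w=2N_0+1.$$
The patience is $L'=Ck^{13}K^2L\log^7T$, with $C$ large enough that $L'$ exceeds a large constant times $(mw+p)\tau$. We assume $N_0\tau\le T$, since otherwise Theorem 2(b) is trivial.

**Tapes:** Stage $a$ has one tape per type, and performs round $u=1,2,\dots$ at time $(u+aw)\tau$. Segment $u$ of its tape $i$ is the interval $((u-1)s_{a-1}\lambda_i,\ us_{a-1}\lambda_i]$.

An item of type $i$ arriving at time $t$ is put at position $t\lambda_i$ in stage 1. For $a<m$, the decoys from round $u$ of stage $a$ are put at independent uniform positions in segment $u$ of stage $a+1$.

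If a pointer moves past the filled part of its tape, the policy supplies fictitious items from a fresh Poisson process. Items later placed behind a pointer are discarded.

**Anchors:** The decoys from round $u$ of stage $m$ become active anchors in round $u+(m-1)w+1$ of stage 1. An anchor stays active until it is served or has been active for $p$ rounds. Let $H^u$ be the count vector of active anchors in round $u$, and put
$$\beta_u=s_m\sum_{b=1}^p2^{-b}\,\mathbf 1\{u-b>(m-1)w\}.$$
For stages $a\ge2$, set $H^u=0$ and $\beta_u=0$.

Define the probability distribution $\kappa_j(S)=x_SS_j/\lambda_j$ and the mean partner vector $\pi^j=\sum_S\kappa_j(S)(S-e_j)$. From (1) and $Mx=\lambda$,
$$\sum_S\kappa_j(S)[S-e_j]_J\le(L\lambda)^J,\qquad\pi^j\le L\lambda,\qquad\sum_j\lambda_j\pi^j=\sum_Sx_S(|S|-1)S\le k\lambda.\tag{4}$$

**The planted batch:** In round $u$, stage $a$ chooses a control $d^u$ with $|d^u_S|\le\gamma_ax_S/2$, and sets
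$$z_S=\big(\gamma_a-\beta_u(|S|-1)\big)x_S+d^u_S\ \in\ [0,\tfrac32\gamma_ax_S].$$
The planted batch is
$$X=G+\sum_SP_S\,S+\sum_{h\text{ served}}(S_h-e_{j(h)}).\tag{5}$$
Here $G\sim\mathrm{Poi}(s_a\lambda)$ counts the decoys, and $P_S\sim\mathrm{Poi}(z_S)$. Each active anchor $h$, of type $j(h)$, is served according to a fair coin, and then $S_h\sim\kappa_{j(h)}$. All these variables are independent.

**The control:** Each stage computes its own control. Let $\Lambda^u$ be the vector of distances that its pointers move in round $u$. Define the noise by
$$\xi^u=\Lambda^u-s_{a-1}\lambda-Md^u,\qquad\xi^B=\sum_{u\in B}\xi^u.\tag{6}$$
Let $\bar\ell$ be the largest $\ell$ with $N_\ell\tau\le T$, so that $\bar\ell+1\le p$. For $0\le\ell\le\bar\ell$, let $Y^\ell,R^\ell$ be the matrices in (2) for $t=2^\ell L$. Put $Y^{(-1)}=0$ and $R^{(-1)}=I$; these are used when the scale index is $-1$.

An *$\ell$-block* is a set of rounds $((b-1)N_\ell,bN_\ell]$. Let $B_\ell(u)$ be the $\ell$-block just before the one containing $u$, or the empty set if there is none. Set
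$$\tilde d^u=-\sum_{\ell=0}^{\bar\ell}\frac{(Y^\ell-Y^{\ell-1})\,\xi^{B_\ell(u)}}{N_\ell}.\tag{7}$$
So when a block ends, the corrections made for its two halves are gradually replaced by one correction for the whole block.

> **Algorithm 1 (round $u$ of stage $a$).**
> 1. Obtain $d^u_S$ by clipping $\tilde d^u_S$ to $[-\gamma_ax_S/2,\ \gamma_ax_S/2]$.
> 2. Read a batch $X$ with the law (5), using Lemma 1.
> 3. Sample the variables on the right of (5) from their conditional law given $X$. Assign the collected items to these roles.
> 4. Propose the $P_S$ groups of each kind $S$, and the groups $S_h$. Execute each proposal whose items are all real and have waited at most $L'$. Discard the other proposals.
> 5. Pass on the decoys.

## 6. Regret Analysis

### 6.1. From a regular plan to an online policy

We first check that feeding anchors back preserves the independence that Lemma 1 needs. Let $\omega_a$ be the internal randomness of stage $a$, including the positions it gives to decoys. The *history* of stage $a$ consists of what it has read and sampled, together with $\omega_{a+1},\dots,\omega_m$.

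**Lemma 3.** *Given the history of a stage before a round, Lemma 1 applies in that round, and the sampled variables have the law described in (5). The anchors, marked by their coins, form a marked Poisson process. In particular, $H^u\sim\mathrm{Poi}(2\beta_u\lambda)$.*

*Proof.* The counts produced by stages $2,\dots,m$ depend only on the output tapes of stage 1 and on $\omega_2,\dots,\omega_m$. So the current anchor counts are determined by the history of stage 1. By Lemma 1(a) and induction over rounds, the unread tapes of stage 1 are Poisson and independent of its history. Continuing them with fictitious points does not change this. Steps 2 and 3 therefore produce the law (5).

Label anchors by round of creation, type and rank, and toss dummy coins for unused labels. Given the history, the output segment and the coins of a round are independent, with fixed laws. Hence the output tapes are Poisson, and the output tapes, the coins and $(\omega_2,\dots,\omega_m)$ are mutually independent.

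The same argument now applies to stages $2,\dots,m$ in turn. Thus the batches of new anchors are independent $\mathrm{Poi}(s_m\lambda)$ vectors. They are functions of the output tapes of stage 1 and $(\omega_2,\dots,\omega_m)$, so they are independent of the coins. ∎

The proof of Theorem 2(b) has three steps. In the first two we fix a stage $a$.

**Step 1 (Bounding the noise):** The next two lemmas are proved in the Appendix. They hold for any $N_0\ge1$ and any history-dependent control within the clipping range.

**Lemma 4.** *In every round, $\|\Lambda^u_i\|_p\le C\tau\lambda_i$.*

**Lemma 5.** *We have $\mathbb E\xi^u=0$. There is an absolute constant $C_1$ such that, for every set $B$ of $N$ consecutive rounds,*
$$\|\xi_i^B\|_p\le C_1p\sqrt N\,\tau\lambda_i.$$
*If moreover $N=N_\ell$ and $t=2^\ell L$, then for every $g\in\mathbb R^n$,*
$$\|g\cdot\xi^B\|_p\le\frac{C_1kp^2}{\sqrt{N_0}}\cdot\frac{N\tau}{t}\,\|g\|_{(t)}.$$

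Together with (2), Lemma 5 gives, for every $\ell$-block $B$,
$$\|(Y^\ell\xi^B)_S\|_p\le\delta N_\ell\tau x_S,\qquad\|(R^\ell\xi^B)_i\|_p\le\delta N_0\tau\lambda_i.\tag{8}$$
The second bound also holds at scale $-1$, for any set of at most $N_0$ consecutive rounds.

To bound $Y^{\ell-1}\xi^B$ in (7), split $B$ into halves. This gives
$$\|\tilde d^u_S\|_p\le2p\delta\tau x_S\le\gamma_ax_S/8.$$
The clipping threshold is four times this bound, so
$$\mathbb E|d^u_S-\tilde d^u_S|\le4^{-p}\tau x_S.\tag{9}$$

**Step 2 (Keeping the pointers on schedule):** Let $u\le T/\tau$. By (6), the pointer positions after round $u$ differ from $us_{a-1}\lambda$ by
$$D^u=\xi^{(0,u]}+M\sum_{v\le u}d^v.$$
Let $\tilde D^u$ be the same expression with $\tilde d$ in place of $d$. Put $u_\ell=N_\ell\lfloor u/N_\ell\rfloor$ and $u_{-1}=u$, and note that $u_{\bar\ell+1}=0$. Also $M(Y^\ell-Y^{\ell-1})=R^{\ell-1}-R^\ell$.

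If the corrections for all completed blocks had been fully applied, $\tilde D^u$ would equal
$$\xi^{(0,u]}-\sum_{\ell=0}^{\bar\ell}(R^{\ell-1}-R^\ell)\,\xi^{(0,u_\ell]}=\sum_{\ell=-1}^{\bar\ell}R^\ell\,\xi^{(u_{\ell+1},u_\ell]}.$$
On the right, each interval with $\ell\ge0$ is empty or a single $\ell$-block. The interval with $\ell=-1$ has fewer than $N_0$ rounds.

At each scale, at most one correction is unfinished. It adds a deterministic fraction of $(R^{\ell-1}-R^\ell)\xi^B$ for one $\ell$-block $B$, which splits into at most three terms covered by (8). There are at most $5p$ terms in all. By (3),
$$\|\tilde D^u_i\|_p\le5p\delta N_0\tau\lambda_i\le N_0s_{a-1}\lambda_i/4.$$
By (9) and $Mx=\lambda$, we also have $\mathbb E|D_i^u-\tilde D_i^u|\le4^{-p}T\lambda_i$. Two applications of Markov's inequality yield
$$\mathbb P\big(|D^u_i|>(w-1)s_{a-1}\lambda_i\big)\le(1+T)4^{-p}\le2T^{-3}.\tag{10}$$

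**Step 3 (Counting the reward):** Call the reading of an item of type $i$ in round $u$ *bad* if its position is outside
$$\big[(u-w)s_{a-1}\lambda_i,\ (u+w-1)s_{a-1}\lambda_i\big].$$
The tape is filled throughout this range. So an item with no bad reading is real, and spends at most $2w\tau$ in each stage. It waits at most $(2mw+p)\tau\le L'$ in all. The number of discarded proposals is therefore at most the number of bad readings.

By Lemma 1(b), the expected number of bad readings equals the expected distance moved outside the range. By (10) for rounds $u-1$ and $u$, pointer $i$ is outside the range at some moment of round $u$ with probability at most $4T^{-3}$. Lemma 4 and Cauchy–Schwarz bound the expected distance by $C\tau\lambda_iT^{-3/2}$. Summing over types, rounds and stages gives at most $Cm$ bad readings in expectation. No union bound over types is needed.

In round $u$, stage $a$ proposes $(\gamma_a+\beta_u)x_S+\mathbb Ed^u_S$ copies of $S$ in expectation, because the anchors contribute $\beta_u|S|x_S$. Since $\mathbb E\tilde d^u=0$, (9) bounds the last term.

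We have $\sum_a\gamma_a=\tau-s_m$, and in stage 1, $\beta_u=s_m(1-2^{-p})$ for $u>(m-1)w+p$. Hence the expected reward by time $t\le T$ is at least
$$t\,r\cdot x-(mw+p+1)\tau-2^{-p}T-m4^{-p}T-Cm\ \ge\ t\,r\cdot x-L'.$$
This proves Theorem 2(b). ∎

### 6.2. From the prophet to a regular plan

*Proof of Theorem 2(a).* Choose $T_0$ with $\mathbb E\,\mathsf{OFF}_L(T_0)/T_0\ge V^{\rm off}(L)-1/T$. Extend the arrivals to the whole line, and cut it into intervals of length $T_0$ at an independent uniform offset. Apply the same optimal rule in each interval, putting unmatched items in singletons. This schedule is stationary. Its matching rates $\hat x$ form a plan with $r\cdot\hat x\ge V^{\rm off}(L)-1/T$.

Fix an ordered list of types with count vector $J$. The sum $\sum_S\hat x_S[S]_J$ is the rate of ordered tuples of distinct items that have these types and belong to one group. All items of such a tuple arrive within $L$ of the first in the list. The rate is thus at most $(2L)^{|J|-1}\lambda^J$, so $\hat x$ is $2L$-thick.

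Now let
$$x^0_S=\frac{|S|!}{S!}\cdot\frac{\lambda^S}{k|S|},\qquad x=(1-1/T)\,\hat x+x^0/T.$$
Multinomial moments give $Mx^0=\lambda$ and $\sum_Sx^0_S[S]_J\le k^{|J|-1}\lambda^J$. Hence $x$ is a $2L$-thick plan with $r\cdot x\ge V^{\rm off}(L)-2/T$. It satisfies $x_S\ge\hat x_S/2$ and $x_S\ge\lambda^S/(k^2T)$.

Fix $t\in[2L,T]$. Let $A$ count the arrivals in $[0,t]$, let $F_S$ count the groups of kind $S$ lying entirely in $[0,t]$, and put $Q=A-MF$. Then $0\le F_S\le[A]_S$ and $\mathbb EF_S\le t\hat x_S\le2tx_S$. The items counted by $Q$ arrive within $L$ of an end of the interval, so $0\le Q_j\le A_j$ and $\mathbb EQ_j\le2L\lambda_j$. Define
$$Y_{Si}=\frac{\mathrm{Cov}(F_S,A_i)}{t\lambda_i},\qquad R_{ji}=\frac{\mathrm{Cov}(Q_j,A_i)}{t\lambda_i}.$$
Taking covariances with $A$ in $MF+Q=A$ gives $MY+R=I$.

Apply Lemma 2 to $F_S$ with $b=2tx_S$, and to $Q_j$ with $S=e_j$ and $b=2L\lambda_j$. In both cases the argument of the logarithm is at most $k^2T^{k+1}$. This gives (2) with $K=Ck\log T$. ∎

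*Proof of Theorem 1.* Take $T=(kL/\eta)^c$ for a large absolute constant $c$. Apply Theorem 2(a) with patience $kL$, and then Theorem 2(b). The resulting $L'$ is at most $Ck^{16}L\log^9T$. For large $c$ we have $(L'+2)/T\le\eta$. Restart the policy every $T$ time units. Its expected reward by time $t$ is at least
$$t\big(V^{\rm off}(L)-2/T\big)-(t/T+1)L'\ \ge\ \big(V^{\rm off}(L)-\eta\big)t-L'.\qquad∎$$

## 7. Concluding Remarks

For fixed $k$, online and clairvoyant matching have the same polynomial trade-off between patience and loss in every instance. Regular plans describe that trade-off without any gap assumption.

The result has limits. The policy needs $\lambda$, and we do not claim that its reading speeds can be computed efficiently. The powers of $k$ and of the logarithm are not optimized, and we do not know whether a factor depending only on $k$ suffices. Because of the logarithms, our bounds do not recover strictly bounded regret for a fixed instance under GPG. Finally, all items have the same patience. Allowing it to depend on the type would cover Gupta's nonqueueable resources, and we leave this open.

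## Appendix A. Proofs

### A.1. Proof of Lemma 4

Write $s=s_a$ and $\gamma=s/k$, and drop the round index. We use the identities
$$[X+H]_U=\sum_J\binom UJ[H]_J[X]_{U-J},\qquad[W]_U[W]_V=\sum_J\binom UJ[V]_J[W]_{U+V-J}.\tag{11}$$

**A polynomial bound on $c_i$.** Condition on the history, and let $\nu$ be the law of (5). Let $\nu_{-h}$ be the law with anchor $h$ omitted, so that $\nu_{-h}\le2\nu$. Counting the items of type $i$ by their source gives
$$\begin{aligned}(X_i+1)\nu(X+e_i)={}&s\lambda_i\nu(X)+\sum_Sz_SS_i\,\nu(X+e_i-S)\\&+\tfrac12\sum_h\sum_S\kappa_{j(h)}(S)\,(S-e_{j(h)})_i\,\nu_{-h}(X+e_i+e_{j(h)}-S).\end{aligned}$$
Keeping only the first term and iterating, we get $\nu(X-U)\le\nu(X)[X]_U/(s\lambda)^U$. Substitute this bound into the other terms, and use $z_S\le sx_S$ and $S_j(S-e_j)_i=S_i(S-e_i)_j$. With $V=S-e_i$,
$$\frac{c_i(X)}{s\lambda_i}\le1+\sum_S\kappa_i(S)\,\frac{[X]_V+\sum_jV_jH_j[X]_{V-e_j}}{(s\lambda)^V}\le1+\Pi(X+H).$$
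Here $\psi_U(W)=[W]_U/(s\lambda)^U$ and $\Pi=\sum_S\kappa_i(S)\psi_{S-e_i}$, and the last step uses (11). The function $\Pi$ is nondecreasing on $\mathbb N^n$.

**A dominating batch.** Raise each $z_S$ to $\frac32\gamma x_S$, and then remove the conditioning. By Lemma 3, the unserved anchors have law $\mathrm{Poi}(\beta\lambda)$. The served anchors with their partners give independent Poisson numbers of each $S$, with means $\beta|S|x_S\le\gamma x_S/2$. Thus $X+H$ is stochastically dominated by the independent sum
$$W=\mathrm{Poi}((s+\gamma)\lambda)+\sum_S\mathrm{Poi}(2\gamma x_S)\,S.$$

Let $\bar s=s+7\gamma$. We claim that $\mathbb E[W]_U\le(\bar s\lambda)^U$ for $|U|\le pk$. By Poisson size-biasing, (11), (4) and induction on $|U|$,
$$\begin{aligned}\mathbb E[W]_{U+e_i}&=(s+\gamma)\lambda_i\,\mathbb E[W]_U+2\gamma\lambda_i\sum_S\kappa_i(S)\,\mathbb E[W+S-e_i]_U\\&\le\lambda_i(\bar s\lambda)^U\big(s+\gamma+2\gamma(1+L/\bar s)^{|U|}\big).\end{aligned}$$
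By (3), the last factor is at most $s+\gamma+2e\gamma\le\bar s$. This proves the claim. Consequently $\mathbb E\psi_U(W)\le(1+7/k)^{pk}\le e^{7p}$ for $|U|\le pk$.

**Moments.** By (11) and (4), $\psi_U\Pi$ is a nonnegative combination of functions $\psi_{U'}$ with $|U'|\le|U|+k$. For $|U|\le pk$, its coefficients sum to at most
$$\sum_J\binom UJ(L/s)^{|J|}=(1+L/s)^{|U|}\le e.$$
Iterating from $\psi_0=1$ gives $\mathbb E\,\Pi(W)^p\le e^p\cdot e^{7p}$. Lemma 1(c), averaged over the history, yields $\|\Lambda_i\|_p\le(1+e^8)s\lambda_i$. ∎

### A.2. Proof of Lemma 5

We use two standard inequalities for $p\ge2$. For martingale differences $\Delta_u$, Burkholder's (1988) inequality and Minkowski's inequality give
$$\Big\|\sum_u\Delta_u\Big\|_p\le p\Big(\sum_u\|\Delta_u\|_p^2\Big)^{1/2}.\tag{12}$$
For a martingale $Z$ started at 0, with jumps at most $b$ and predictable variation $\langle Z\rangle$, the martingale Rosenthal inequality (Hitczenko 1990) gives
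$$\|Z_\infty\|_p\le Cp\big(\|\langle Z\rangle_\infty\|_{p/2}^{1/2}+b\big).\tag{13}$$
It extends to the continuous-time martingales below by discretization. Write $|g|_\lambda^2=\sum_i\lambda_ig_i^2$ and $|g|_\infty=\max_i|g_i|$.

Let $\mu^u$ be the conditional mean of $\Lambda^u$ given the history. It is also the conditional mean of the batch $X^u$, so $\mu^u=s_a\lambda+Mz+\frac12\sum_jH^u_j\pi^j$. By (4) and (6),
$$\xi^u=(\Lambda^u-\mu^u)+\tfrac12\sum_j(H^u_j-2\beta_u\lambda_j)\,\pi^j.\tag{14}$$
Both terms have mean zero.

**The anchor term.** For any $f\in\mathbb R^n$, the sum $\frac12\sum_{u\in B}\sum_j(H_j^u-2\beta_u\lambda_j)f_j$ is a centered integral over the marked Poisson process of anchors. Each anchor is active for at most $p$ rounds. The integral therefore has jumps at most $p|f|_\infty$ and variance at most $pN\tau|f|_\lambda^2$. By (13), its $L^p$ norm is at most
$$Cp\big(\sqrt{pN\tau}\,|f|_\lambda+p|f|_\infty\big).$$
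For $f_j=\pi^j_i$, (4) gives $|f|_\infty\le L\lambda_i$ and $|f|_\lambda^2\le kL\lambda_i^2$. By (3), the norm is then at most $Cp\sqrt N\tau\lambda_i$. For $f_j=g\cdot\pi^j$, Cauchy–Schwarz and (4) give $|f|_\infty\le k|g|_\infty$ and $|f|_\lambda\le k|g|_\lambda$.

**The martingale term.** Lemma 4 and (12) bound coordinate $i$ of $\sum_{u\in B}(\Lambda^u-\mu^u)$ by $Cp\sqrt N\tau\lambda_i$ in $L^p$. This proves the first inequality of the lemma.

For general $g$, write $\Lambda^u-\mu^u=(X^u-\mu^u)-(X^u-\Lambda^u)$ and treat the two parts separately.

- By Lemma 1(b), $\sum_ug\cdot(X^u-\Lambda^u)$ is the final value of a martingale with jumps at most $|g|_\infty$ and predictable variation $\sum_{u,i}g_i^2\Lambda^u_i$.
- For $\sum_ug\cdot(X^u-\mu^u)$ we use a different filtration. In each round, first reveal the Poisson variables in (5) as Poisson processes, then the anchors' outcomes one by one, and then the rest of the round. The jumps are at most $2k|g|_\infty$. Since $(g\cdot S)^2\le k\sum_ig_i^2S_i$, the predictable variation is at most $k\sum_{u,i}g_i^2\mu_i^u$.

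By Lemma 4, both variations have $L^{p/2}$ norm at most $CkN\tau|g|_\lambda^2$. Applying (13) and adding the anchor term gives
$$\|g\cdot\xi^B\|_p\le Ckp^2\big(\sqrt{N\tau}\,|g|_\lambda+|g|_\infty\big).\tag{15}$$

**Combining the bounds.** Let $b=\|g\|_{(t)}$, and take an optimal decomposition $g=g'+g''$. Move to $g''$ the coordinates of $g'$ that exceed $b$ in absolute value. Afterwards $\sqrt t\,|g'|_\lambda$, $|g'|_\infty$ and $t\sum_i\lambda_i|g_i''|$ are each at most $b$.

Put $D=N\tau/t\ge N_0$. Apply (15) to $g'$, and the coordinate bound with Minkowski's inequality to $g''$:
$$\|g\cdot\xi^B\|_p\le Ckp^2(\sqrt D+1)\,b+\frac{CpDb}{\sqrt N}\le\frac{Ckp^2Db}{\sqrt{N_0}}.\qquad∎$$

### A.3. Proof of Corollary 1

Take $Y_{Si}=x_SS_i/\lambda_i$ at every scale. Then $\|Y_S\|_{(t)}\le ktx_S$, and $R=I-MY$ has entries $R_{ji}=-\pi^i_j$. By (4) with $L_0$ in place of $L$,
$$\|R_j\|_{(t)}^2\le t\sum_i\lambda_i(\pi^i_j)^2\le kL_0T\lambda_j^2.$$
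So $x$ is $(\sqrt{L_0T},k,T)$-regular, and Theorem 2(b) applies. ∎

### A.4. Proof of Theorem 3

Put $v=\mathsf{OPT}(\lambda)$, $\lambda f=\int f\,d\lambda$ and $|f|_1=\lambda|f|$. We will show that, for large $L$,
$$v-V^{\rm off}(L)=O(L^{-1/q}\log^4L).\tag{16}$$
Theorem 1 and Remark 1, with $\eta=L^{-1/q}$, then give the loss bound. Taking $L=T^{q/(q+1)}$ gives the regret bound.

**Dual prices.** Take $N=2^b\in[L,2L)$ consecutive slots of length $L/2$, with total length $T_0$. Allow matches only within a slot or between adjacent slots. By duality for bipartite matching, there are nonnegative prices on the items that cover every allowed pair and sum to at most $\mathsf{OFF}_L(T_0)$.

Let $\varphi_s$ be the transform of the prices of the $\mathcal Y$-items in slot $s$. Here each type takes the lowest price of its items, and absent types have price $\infty$. Define $\chi_s$ in the same way from the $\mathcal X$-items, and put $\varphi_0=\chi_0=0$. Let
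$$\alpha_s=\max\{\varphi_{s-1},\varphi_s,\chi_s^*\}\ \text{ on }\mathcal X,\qquad\alpha_s=\max\{\chi_{s-1},\chi_s,\varphi_s^*\}\ \text{ on }\mathcal Y.$$
Maxima of transforms are transforms, so $\alpha_s\in\mathcal A$. The price of each item in slot $s$ is at least the value of $\alpha_s$ at its type.

Both $(\varphi_s,\varphi_s^*)$ and $(\chi_s^*,\chi_s)$ are feasible for the dual of (SPP), and both lie below $\alpha_s$. Hence $\Delta_s=\lambda\alpha_s-v$ is nonnegative. It bounds the integral of $\alpha_s-\varphi_s$ over $\mathcal X$, and that of $\alpha_s-\chi_s$ over $\mathcal Y$.

Since $\alpha_{s+1}$ dominates $\varphi_s$ and $\chi_s$, we get $\lambda(\alpha_s-\alpha_{s+1})^+\le2\Delta_s$. Therefore
$$\Gamma:=\sum_{s<N}|\alpha_{s+1}-\alpha_s|_1\le4\sum_s\Delta_s+1.$$
For a time interval $I$, let $g_I(f)$ be $|I|\,\lambda f$ minus the sum of $f$ over the items in $I$. Summing the prices gives
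$$vT_0-\mathsf{OFF}_L(T_0)\le\sum_sg_{\text{slot }s}(\alpha_s)-\tfrac L8(\Gamma-1).$$

**Dyadic decomposition in time.** Let $I$ range over the whole interval and the right halves of all dyadic intervals of slots. For the whole interval, put $f_I=\alpha_1$. For a right half, let $f_I$ be $\alpha$ at its first slot minus $\alpha$ at the first slot of its parent.

Then $\alpha_s$ is the sum of $f_I$ over the intervals containing slot $s$. Also $\sum_I|f_I|_1\le b\Gamma+1$ and $\sum_I|I|\le(b+1)T_0$. Since $0\in\mathcal A$,
$$vT_0-\mathsf{OFF}_L(T_0)\le\frac L4+\sum_I\ \sup_{f\in\mathcal A-\mathcal A}\Big\{g_I(f)-\frac L{8b}|f|_1\Big\}.\tag{17}$$

**Chaining.** Let $\varepsilon_l=2^{-l}$ and $\ell=\lfloor(\log L)/q\rfloor\ge1$. For $1\le l\le\ell$, approximate $f$ within $2\varepsilon_l$ by a difference of net elements. Shrink this approximation toward zero by $2\varepsilon_l$, and call the result $f_l$. Put $f_0=0$. Then $|f_l|\le|f|$ and $|f-f_l|\le4\varepsilon_l$ pointwise.

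The increment $h=f_l-f_{l-1}$ satisfies $|h|\le12\varepsilon_l$ and $|h|_1\le2|f|_1$. It ranges over at most $\exp(4H_0\varepsilon_l^{-q})$ functions.

Set $\theta=L/(16b\ell|I|)\le1$ and $\zeta=\theta/(12\varepsilon_l)$. The Poisson exponential formula gives
$$\mathbb Ee^{\zeta g_I(h)}\le\exp\big(|I|\,\zeta^2\lambda(h^2)\big)\le\exp\big(\zeta\theta|I|\,|h|_1\big).$$
Hence the expected maximum of $g_I(h)-\theta|I|\,|h|_1$ over these increments is at most $48H_0\varepsilon_l^{1-q}/\theta$.

The penalties of the $\ell$ increments sum to at most $L|f|_1/(8b)$. The remainder $f-f_\ell$ contributes at most $8\varepsilon_\ell|I|$ in expectation, uniformly in $f$. So each supremum in (17) has expectation at most
$$C|I|\Big(\varepsilon_\ell+\frac{b\ell H_0}L\sum_{l\le\ell}\varepsilon_l^{1-q}\Big)=O\big(|I|\,L^{-1/q}\log^3L\big).$$
Summing over $I$ and dividing by $T_0\ge L^2/2$ proves (16).

**The two reward classes.** Transforms of a Lipschitz reward are bounded and uniformly Lipschitz, so they have entropy $O(\varepsilon^{-d})$. Transforms of a twice continuously differentiable reward also become convex after adding a fixed quadratic, a fact used in the static setting by Manole and Niles-Weed (2024). Uniformly bounded, uniformly Lipschitz convex functions on $[0,1]^d$ have sup-norm entropy $O(\varepsilon^{-d/2})$ (Bronshtein 1976). ∎
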